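\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title[Universality for anisotropic minimizers]{Universal behavior of anisotropic minimizing hypersurfaces at singular points and at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rescalings of anisotropic minimizing hypersurfaces can follow arbitrary dynamics. Up to a $C^1$-small error, every vector field on a Euclidean ball is induced by dilations on a family of hypersurfaces in $\bR^4$ which minimize an analytic elliptic integrand. For vector fields on $\bR^d$, $d\ge3$, the same holds in $\bR^{2d+2}$ with integrands arbitrarily $C^2$-close to area. In particular, there are minimizers with no self-similar blow-up, and complete smooth stable hypersurfaces with no self-similar blow-down. We also prove that for integrands close to area the singular set in $\bR^8$ is locally finite.
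\end{abstract}
\maketitle

\section{Introduction}

The Bernstein problem and the regularity theory of area minimizers rest on one principle: by the monotonicity formula, rescalings of a minimizer subconverge to cones. Both are thus reduced to the classification of cones, which are flat up to $\bR^7$ by Simons \cite{Simons} and can be singular in $\bR^8$ by Bombieri-De Giorgi-Giusti \cite{BDG}. Simon \cite{Simon} showed that the limit cone is unique when its singularity is isolated. The stable Bernstein problem has now been solved in the remaining dimensions by Chodosh-Li \cite{CL1}, Chodosh-Li-Minter-Stryker \cite{CLMS}, Mazet \cite{Mazet} and Hong-Li-Wang \cite{HLW}.

By an \emph{integrand} we mean a smooth positive $1$-homogeneous function $F$ on $\bR^{n+1}\setminus\{0\}$ with $D^2F(z)>0$ on $z^\perp$. Norms of integrands are taken on $\bS^n$. A set $E$ is an \emph{$F$-minimizer} if it minimizes
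$$P_F(E)=\int_{\partial^*E}F(\nu)$$
under compactly supported changes. Its \emph{blow-ups} at the origin are the $L^1_{loc}$ limits of $e^{-t_j}E$ with $t_j\to-\infty$. Its \emph{blow-downs} are the limits with $t_j\to+\infty$.

For $F$ close to area, complete two-sided stable $F$-minimal hypersurfaces are flat in $\bR^3$ by Lin \cite{Lin}, in $\bR^4$ by Chodosh-Li \cite{CL2}, and in $\bR^5$ and $\bR^6$ by Li-Xia \cite{LX}. In \cite{CL2,LX} the main step is Euclidean volume growth under a pinching condition on $D^2F$. For entire graphs see Chen-Lan \cite{ChenLan}. Singular minimizers are controlled by the following result.

\begin{theo}[\cite{ASS}]\label{ASS}
The singular set of an $F$-minimizer in $\bR^{n+1}$ has zero $(n-2)$-dimensional measure. Given $s>0$, if $F$ is sufficiently $C^3$-close to area, then the singular set is empty for $n\le6$ and has dimension at most $n-7+s$ for $n\ge7$.
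\end{theo}

Morgan \cite{Morgan} found a singular minimizing cone in $\bR^4$, and Mooney-Yang \cite{MY1,MY2} constructed smooth minimizers and entire graphs asymptotic to such cones. For a general integrand the usual monotonicity formula fails, by Allard \cite{Allard}, and the lack of a substitute is the basic obstacle in the subject; see De Rosa \cite{DR}. One would like to know what structure replaces conicality, for instance whether some blow-up is at least self-similar. Our main theorem says that the rescalings of a minimizer can be as complicated as the orbits of an arbitrary ordinary differential equation.

\begin{theo}\label{main}
Let $\cV$ be a smooth vector field on $\bR^d$, let $B\subset\bR^d$ be a closed ball and let $\eta>0$. Assume that
\begin{itemize}
\item[(i)] $n=3$ and $d$ is arbitrary, or
\item[(ii)] $d\ge3$ and $n=2d+1$.
\end{itemize}
Then there are an even real analytic integrand $F$ on $\bR^{n+1}$, a constant $c>0$, and a $C^1$ vector field $\cV'$ with $\|\cV'-\cV\|_{C^1(B)}<\eta$, having the following property. Let $\Phi_t$ be the flow of $\cV'$ and let
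$$\Lambda=\{\omega:\Phi_t(\omega)\in B\text{ for all }t\in\bR\}.$$
There is a continuous injective map $\omega\mapsto E_\omega$ from $\Lambda$ to the $F$-minimizers in $\bR^{n+1}$ such that the singular set of $\partial E_\omega$ is $\{0\}$ and
$$e^{-t}E_\omega=E_{\Phi_{ct}(\omega)}\qquad\text{for all }t\in\bR.$$
In case {\rm(ii)} we also have $\|F-1\|_{C^2}<\eta$. The conclusion persists, with another $\cV'$, under $C^\infty$-small perturbations of $F$.
\end{theo}

The blow-ups and blow-downs of $E_\omega$ are therefore the $\alpha$- and $\omega$-limit sets of an orbit. Since hyperbolic sets are structurally stable, each of them is realized exactly, up to orbit equivalence.

\begin{coro}\label{cor}
\begin{itemize}
\item[(a)] For each $k\ge3$ there is a minimizer of an analytic integrand on $\bR^4$ whose blow-ups at one point form a closed $k$-manifold.
\item[(b)] In $\bR^4$, and in $\bR^8$ with $F$ arbitrarily $C^2$-close to area, there is a minimizer of an analytic integrand none of whose blow-ups at $0$ is invariant under any map $\lambda Q$ with $\lambda>1$ and $Q\in O(n+1)$.
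\end{itemize}
\end{coro}

So cones, discretely self-similar sets and spirals together do not suffice to describe singular points. The dimensions in (b) are the first in which Theorem \ref{ASS} allows singularities. The same behavior occurs at infinity for the complete smooth stable hypersurfaces studied in \cite{CL2,LX}.

\begin{theo}\label{smooth}
The integrand in Theorem \ref{main} can be chosen so that the following also holds. For every minimal set $\Lambda_0\subset\Lambda$ of the flow there is an $F$-minimizer in $\bR^{n+1}$ with smooth connected boundary whose blow-downs are exactly the sets $E_\omega$, $\omega\in\Lambda_0$.
\end{theo}

These boundaries are properly embedded, stable, and have Euclidean volume growth. In $\bR^8$ no pinching of $D^2F$, however tight, makes them asymptotically self-similar. One part of the classical picture does survive there, and it sharpens Theorem \ref{ASS}.

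\begin{theo}\label{finite}
There are $\eta,N_0>0$ such that, if $F$ is an integrand on $\bR^8$ with $\|F-1\|_{C^2}<\eta$, then every $F$-minimizer in $B_1$ has at most $N_0$ singular points in $B_{1/2}$.
\end{theo}

We do not decide whether the singular set can have dimension larger than $n-3$ for a general integrand, a question recorded in \cite{DR}.

Let us describe the proof of Theorem \ref{main}. We work near the cone $\{|x|=|y|\}$. In the variable $t=\log|X|$, where $X$ is the position vector, the $F$-minimal surface equation is an autonomous elliptic equation on a cylinder, and it has a center manifold in the sense of Kirchg\"assner \cite{Kir} and Mielke \cite{Mielke}. The idea of prescribing a reduced vector field through the linear independence of products of eigenfunctions is due to Pol\'a\v cik \cite{Pol}, for parabolic equations. Here the equation is variational, and the obvious perturbations of $F$ give only gradient fields. The main observation is that, once the symmetry of the Jacobi operator is broken, changing $F$ along the Gauss image of the cone produces an arbitrary skew-symmetric linear term. Fields of the form ``linear plus gradient'' then contain all dynamics on slow manifolds. Minimality follows from a stable version of the subcalibration argument of De Philippis-Paolini \cite{DPP}.

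\section{Preliminaries}

We use the following standard facts; see \cite{ASS,DPM}, and \cite{Fig} for estimates depending only on $C^2$ bounds.

\begin{prop}\label{compact}
Let $F_j\to F$ in $C^2$ be integrands, and let $E_j$ be $F_j$-minimizers in an open set. In balls $B_r$ centered on $\partial E_j$, the volumes of $E_j$ and of its complement are uniformly comparable to $r^{n+1}$, and the perimeter to $r^n$. A subsequence converges in $L^1_{loc}$ to an $F$-minimizer $E$, with convergence of the boundaries and of the perimeter measures. Near a regular point of $\partial E$, the $\partial E_j$ are regular and converge in $C^1$.
\end{prop}

Write $X=(x,y)\in\bR^m\times\bR^m$, $n=2m-1$, and $J(x,y)=(x,-y)$. The cone $C=\{|x|=|y|\}$ has link
$$\Sigma=\{\theta=(\sigma,\tau)/\sqrt2:\ \sigma,\tau\in\bS^{m-1}\}$$
and normal $\nu(\theta)=J\theta$. The symbols $\nabla$ and $\Delta$ refer to $\Sigma$. We put
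$$\Box=\Div(J\nabla\,\cdot)=2(\Delta_\sigma-\Delta_\tau).$$
Off $\{x=0\}\cup\{y=0\}$ we use the coordinates
$$X=e^t(\theta\cos\phi+\nu(\theta)\sin\phi),\qquad|\phi|<\pi/4.$$
For a small function $u(t,\theta)$ let $E(u)=\{\phi<u\}$ and $M(u)=\{\phi=u\}$. Then $e^{-t_0}E(u)=E(u(\cdot+t_0,\cdot))$. The outer normal of $M(u)$ is
\begin{equation}\label{normal}
\nu(\theta)-(u+u_t)\theta-\nabla u+\text{higher order terms}.
\end{equation}
We set $\cH(F,u)=-e^t\Div_{M(u)}DF(\nu)$, regarded as a function of $(t,\theta)$. It is linear in $F$, and it vanishes exactly when $M(u)$ is $F$-minimal.

The Jacobi operator is $\Div(\Psi\nabla\,\cdot)+\tr(\Psi A^2)$, where $\Psi=D^2F(\nu)$ and $A$ is the shape operator. On $C$ we have $A=e^{-t}J$ on $T\Sigma$ and $A\theta=0$. Split $\Psi$ along $\bR\theta\oplus T\Sigma$ into a function $a=\Psi(\theta,\theta)$, a vector field $\mathbf b$ and a symmetric tensor $T$. Applying the Jacobi operator to $e^tu$, we find that if $\cH(F,0)=0$, the linearization of $\cH(F,\cdot)$ at $0$ is
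\begin{equation}\label{jacobi}
\begin{aligned}
Pu={}&a(\partial_t+1)(\partial_t+n-1)u+(\partial_t+n-1)\,\mathbf b\cdot\nabla u\\
&+(\partial_t+1)\Div(\mathbf bu)+\Div(T\nabla u)+(\tr T)u.
\end{aligned}
\end{equation}

Our starting point is
$$F_0(z',z'')=2^{\frac12-\frac1p}\big(|z'|^p+|z''|^p\big)^{1/p}$$
in one of two cases.

\textbf{Case 1.} $m=2$ and $p\ge10$ is an even integer.

\textbf{Case 2.} $m\ge4$ and $p=2$, so that $F_0$ is the area integrand.

\noindent In both cases $\cH(F_0,0)=0$, $a=p-1$, $\mathbf b=0$ and $T=\mathrm{Id}$.

Perturbations of $F_0$ are written as follows. For $g(\theta,s)$ supported in $|s|<1/2$, define a smooth $1$-homogeneous function by
$$[g](\rho\,\nu(\theta)+s\theta)=\rho\,g(\theta,s/\rho),\qquad|s|<\rho,$$
extended by zero. It is even if $g$ is even in $\theta$. For $G\in C_c^\infty(\Sigma\times\bR)$ and small $\delta>0$ we put
\begin{equation}\label{fG}
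\eps=\delta^2,\qquad f_{G,\delta}=\delta\eps^2\,[G(\theta,s/\eps)].
\end{equation}
Note that $\|f_{G,\delta}\|_{C^2}=O(\delta)$, although the third derivatives are large.

\section{Minimality of hypersurfaces near the cone}

\begin{lemm}\label{sub}
There is a $0$-homogeneous $C^2$ unit vector field $N_*$ on $\bR^{n+1}\setminus\{0\}$, equal to $\nu$ on $C$, such that $D_*=|X|\Div DF_0(N_*)$ has the sign of $|x|-|y|$ and has nonzero normal derivative on $C$.
\end{lemm}

\begin{proof}
Let $\varrho=|x|/|y|$. Take $N_*$ parallel to $(R(\varrho)x/|x|,-y/|y|)$, with $R(1/\varrho)=1/R(\varrho)$. By symmetry we may assume $\varrho\ge1$. Direct differentiation shows that $D_*$ is a positive multiple of
\begin{equation}\label{bracket}
(m-1)\Big(\frac{R^{p-1}}{\varrho}-1\Big)-(p-1)\frac{R^{p-2}R'(\varrho R-1)}{R^p+1}.
\end{equation}
For $R=\varrho^\gamma$ and $l=\log\varrho$, this is in turn a positive multiple of
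$$(m-1)\sinh\Big(\Big(\gamma p-\frac{\gamma+1}2\Big)l\Big)-\big(m-1+(p-1)\gamma\big)\sinh\Big(\frac{\gamma+1}2\,l\Big).$$
Take $\gamma=1/2$ in Case 1 and $\gamma=5/2$ in Case 2. The derivative at $l=0$ is then $(p-9)/8$ and $(12m-47)/8$ respectively, which is positive. The first $\sinh$ has the larger argument, so the expression is positive for all $l>0$.

In Case 2 we use $R=\varrho^{5/2}$ everywhere, and $N_*$ is $C^2$. In Case 1 we use $R=\varrho^{1/2}$ on $[1,2]$ and continue it smoothly, with $1/2\le\varrho R'/R\le1$, to a multiple of $\varrho$ near infinity. Then $N_*$ is smooth, and for $\varrho\ge2$ the quantity \eqref{bracket} is at least $2^{(p-3)/2}-p>0$. Finally, on $\{y=0\}$ we have $D_*=(m-1)2^{\frac12-\frac1p}>0$.
\end{proof}

\begin{prop}\label{minimal}
There is $\eta_0>0$ with the following property. Fix $G$ and $K>0$, and let $\delta$ be small depending on them. Suppose that $F=F'+f_{G,\delta}$ is an integrand with $\|F'-F_0\|_{C^3}<\eta_0$, that $\|v\|_{C^4(\bR\times\Sigma)}\le K$, and that $\cH(F,\eps v)=0$. Then every nontrivial compactly supported change of $E(\eps v)$ strictly increases $P_F$.
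\end{prop}

\begin{proof}
Put $u=\eps v$ and $E=E(u)$, and let $\nu_u(t,\theta)$ be the normal of $M(u)$. With a fixed cutoff $\chi(\phi)$ equal to $1$ near $0$, set
$$N(t,\theta,\phi)=N_*(\theta,\phi-\chi u)+\chi\,(\nu_u-\nu(\theta)),\qquad W=DF(N).$$
On $M(u)$ we have $N=\nu_u$. Since $D^2F(\nu_u)\nu_u=0$, it follows that $\Div W=\Div_{M(u)}DF(\nu_u)=0$ there.

We claim that $|X|\Div W$ is close to $D_*$ in $C^1(\bR\times\bS^n)$. The contribution of $F'$ is close to $D_*$ when $\eta_0$ and $\delta$ are small. The field $Df_{G,\delta}(N)$ is supported where $|\phi|\le C\eps$. In the variables $(t,\theta,\hat\phi)$ with $\hat\phi=\phi/\eps$, it has the form
$$\delta\eps\,w\,\frac X{|X|}+\delta\eps^2\,Y,$$
where the function $w$ and the field $Y$ are bounded in $C^2$. Indeed, the leading term comes from differentiating $G$ in $s$, and the gradient of $s$ at $N$ is $X/|X|+O(\eps)$. The divergence of the radial term involves no $\phi$-derivative. Hence $|X|\Div Df_{G,\delta}(N)$ is $O(\delta\eps)$ in $C^1$ with respect to $(t,\theta,\hat\phi)$, and so it is $O(\delta)$ in $C^1$ with respect to $(t,\theta,\phi)$. This proves the claim.

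By Lemma \ref{sub}, $\Div W$ is therefore negative in $E$ and positive outside $\overline E$. By convexity $W\cdot\nu'\le F(\nu')$ for all $\nu'$, with equality for the normal of $\partial E$. Since $W$ is bounded, the origin does not contribute in the divergence theorem. For a competitor $E'$, in a large ball we obtain
$$P_F(E')-P_F(E)\ge\int_{E'\triangle E}|\Div W|.\qedhere$$
\end{proof}

We now fix an integrand $F_*$ with $\|F_*-F_0\|_{C^3}<\eta_0/2$ which agrees with $F_0$ near $\Sigma$ and is a symmetric function of $|z'|$ and $|z''|$. In Case 2 take $F_*=F_0$.

In Case 1, $D^2(F_0^p)$ degenerates only on $\{z'=0\}\cup\{z''=0\}$, in the directions normal to these planes. Let $Q$ be smooth, $p$-homogeneous, symmetric in $|z'|,|z''|$, zero near $\Sigma$, and equal to $|z'|^{p-2}|z''|^2$ near $\{z''=0\}$. Then $D^2Q$ is positive in the degenerate directions. Hence $D^2(F_0^p+\mu Q)>0$ for small $\mu>0$, and we take $F_*=(F_0^p+\mu Q)^{1/p}$.

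\section{A deformation of the integrand}

Let $\chi(s)$ be a cutoff equal to $1$ near $0$. For a small function $b$ on $\Sigma$ set
$$F_1=F_*+\Big[\chi(s)\frac{s^2\,b(\theta)}{2(n-1)}\Big].$$
This changes only the coefficient $a$ in \eqref{jacobi}, which becomes $a=p-1+b/(n-1)$. So $C$ is $F_1$-minimal, and the linearized operator is
\begin{equation}\label{P1}
P_1=a(\partial_t^2+n\partial_t)+S_0+b,\qquad S_0=\Delta+(n-1)p.
\end{equation}
For two functions $\varphi_i,\varphi_j$ on $\Sigma$ we write
$$\Theta_{ij}=\Box(\varphi_i\Box\varphi_j-\varphi_j\Box\varphi_i).$$
The next lemma provides the non-gradient terms.

\begin{lemm}\label{skew}
For $h\in C^\infty(\Sigma)$ let $q=-\Box h/(n-1)$ and $f_h=[\chi(s)(h+sq)]$. Then $\cH(f_h,0)=0$. If $P_h$ is the corresponding operator \eqref{jacobi} and $\varphi_i,\varphi_j\in\ker(S_0+b)$, then
$$\int_\Sigma(\varphi_iP_h\varphi_j-\varphi_jP_h\varphi_i)=\frac n{n-1}\int_\Sigma h\,\Theta_{ij}.$$
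\end{lemm}

\begin{proof}
We have $Df_h(\nu(\theta))=h\nu+q\theta+J\nabla h$. Its divergence on $\Sigma$ is $(n-1)q+\Box h=0$. Differentiating it along $e\in T\Sigma$ and taking the $\theta$-component gives $\mathbf b\cdot Je=(\nabla q-J\nabla h)\cdot e$. Thus $\mathbf b=J\nabla q-\nabla h$.

The field $I=\varphi_i\nabla\varphi_j-\varphi_j\nabla\varphi_i$ is divergence free. By \eqref{jacobi}, the left-hand side equals
$$n\int\mathbf b\cdot I=-n\int q\Div(JI)=-n\int q\,(\varphi_i\Box\varphi_j-\varphi_j\Box\varphi_i).$$
Inserting the value of $q$ finishes the proof.
\end{proof}

In Case 2 with $b=0$, all the $\Theta_{ij}$ vanish. This is why the symmetry has to be broken first.

\begin{prop}\label{kernel}
Let $N,D\ge2$. In Case 1 let $p$ be suitably chosen depending on $N$ and $D$. In Case 2 assume $N=2m-2$. Then there are even functions $b$, arbitrarily small in $C^\infty$, such that $\ker(S_0+b)$ has a basis of even functions $\varphi_1,\dots,\varphi_N$ with the following properties.
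\begin{itemize}
\item[(a)] For each $j\le D$, the monomials of degree $j$ in $\varphi_1,\dots,\varphi_N$ are linearly independent.
\item[(b)] The functions $\Theta_{ij}$, $i<j$, are linearly independent.
\end{itemize}
\end{prop}

\begin{proof}
Let $K_0=\ker S_0$, and let $S_0^{-1}$ be the inverse of $S_0$ on $K_0^\perp$, extended by zero. Suppose that $e_1,\dots,e_N\in K_0$ are even and satisfy (a). Suppose also that $b_0$ is even and that the form $Q_{b_0}(e,e')=\int b_0ee'$ on $K_0$ has null space exactly $K_1=\mathrm{span}\{e_i\}$.

Take $b=\mu(b_0+c)$ with $c\in\mathrm{span}\{e_ie_j\}$. Lyapunov-Schmidt reduction identifies $\ker(S_0+b)$ with the null space of a symmetric form $Q_{b_0}+Q_c+O(\mu)$ on $K_0$, depending smoothly on $(\mu,c)$. Eliminating the nondegenerate block leaves the form $Q_c|_{K_1}+O(|\mu|+|c|^2)$ on $K_1$. By (a), the map $c\mapsto Q_c|_{K_1}$ is an isomorphism onto the symmetric forms. So the implicit function theorem gives $c(\mu)=O(\mu)$ for which the form on $K_1$ vanishes. For small $\mu\ne0$ the kernel is then $N$-dimensional, with basis
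\begin{equation}\label{basis}
\varphi_i=e_i+\mu e_i'-\mu S_0^{-1}(b_0e_i)+O(\mu^2),\qquad e_i'\in K_0.
\end{equation}
Since $b$ is even, we may replace each $\varphi_i$ by its even part. Property (a) persists for small $\mu$. It remains to choose $e_i$ and $b_0$ so that (b) holds.

\textbf{Case 1.} Use angular coordinates $\vartheta\in(\bR/2\pi\mathbb Z)^2$ on $\Sigma$, and identify frequencies with Gaussian integers. The space $K_0$ is spanned by $\cos(k\cdot\vartheta)$ and $\sin(k\cdot\vartheta)$ with $|k|^2=p$. On these, $\Box$ acts as multiplication by $-2\operatorname{Re}k^2$. Choose $L$ with $5^L>2D$, and put
$$\beta=\frac{2+\mathrm i}{2-\mathrm i},\qquad k_j=(1+\mathrm i)5^{NL}\beta^{jL},\qquad p=2\cdot5^{2NL},\qquad e_j=\cos(k_j\cdot\vartheta).$$
The $k_j$ are Gaussian integers divisible by $1+\mathrm i$, so the $e_j$ are even.

In an integer relation $\sum n_jk_j=0$, the last nonzero $n_j$ is divisible by $(2-\mathrm i)^L$, hence by $5^L$. So there is no nontrivial relation with all $|n_j|\le2D$. Consequently, among the monomials of degree $|\alpha|\le D$, the frequency $\sum\alpha_jk_j$ occurs only in $e^\alpha$. This gives (a).

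Since $\beta$ is not a root of unity, the numbers $\operatorname{Re}k_j^2$ are distinct and $\operatorname{Re}(k_ik_j)\neq0$. Also $(k_i+k_j)^2$ is a nonzero real multiple of $k_ik_j$. Hence the function $\Theta_{ij}$ formed from $e_i,e_j$ contains the frequency $k_i+k_j$, and no other pair does. So (b) holds for the $e_j$, and thus for the $\varphi_j$.

Finally, take $b_0=1-2\sum_j\cos(2k_j\cdot\vartheta)$. If $|k|=|k'|=|k_j|$ and $k+k'=2k_j$, then $k=k'=k_j$. Therefore $Q_{b_0}$ is diagonal in the trigonometric basis, and it vanishes exactly on the $e_j$.

\textbf{Case 2.} Now $K_0$ is spanned by the products $\sigma_i\tau_j$, and $\Box K_0=0$. Let $e_1,\dots,e_N$ be the functions $\sigma_j\tau_m$ and $\sigma_m\tau_j$ with $j<m$. They are local coordinates near $\sigma=\tau=(0,\dots,0,1)$, so (a) holds.

For $b_0=\sum c_{ij}\sigma_i^2\tau_j^2$ the form $Q_{b_0}$ is diagonal. Its diagonal can be prescribed, because $\int\sigma_i^2\sigma_k^2$ is proportional to the invertible matrix $1+2\delta_{ik}$. We make it vanish exactly on the $e_j$. Adding to $b_0$ products of spherical harmonics of total degree greater than $4$ does not change $Q_{b_0}$.

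Let $\mathcal A=\Box S_0^{-1}$. For a skew-symmetric matrix $\kappa$, formula \eqref{basis} gives
$$\sum_{i<j}\kappa_{ij}\Theta_{ij}=-\mu\,T_\kappa b_0+O(\mu^2),\qquad T_\kappa=\Box\sum_{i,j}\kappa_{ij}\,e_i\,[\mathcal A,e_j].$$
The operator $\mathcal A$ is pseudodifferential, with principal symbol $\mathfrak a=(|\xi'|^2-|\xi''|^2)/|\xi|^2$. So $T_\kappa$ has order one, and its principal symbol is a nonzero multiple of
$$(|\xi'|^2-|\xi''|^2)\sum_{i,j}\kappa_{ij}\,e_i\,\partial_\xi\mathfrak a\cdot de_j.$$
The vectors $\partial_\xi\mathfrak a$ are parallel to $(|\xi''|^2\xi',-|\xi'|^2\xi'')$ and span the tangent space. Hence the symbol vanishes identically only if $\sum\kappa_{ij}e_i\,de_j=0$, that is, only if $\kappa=0$.

For $\kappa\neq0$ it follows that $T_\kappa$ is not smoothing, even on even functions, as one sees by localizing near two antipodal points. So it is nonzero on even products of harmonics of arbitrarily high degree. Moreover, $T_\kappa$ shifts total degrees by at most $4$. We add to $b_0$ finitely many such products, of widely separated degrees, each chosen to lower the dimension of $\{\kappa:T_\kappa b_0=0\}$. When this space is trivial, (b) holds for small $\mu\ne0$.
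\end{proof}

Properties (a) and (b) do not depend on the basis. From now on we normalize $\int_\Sigma a\varphi_i\varphi_j=\delta_{ij}$, and we write $\xi\cdot\varphi=\sum\xi_i\varphi_i$.

\section{Center manifolds and proof of Theorem \ref{main}}

\subsection{The reduced vector field}
Consider
\begin{equation}\label{F}
F=F_1+\delta f_h+f_{G,\delta}+g,
\end{equation}
where $g$ is any smooth $1$-homogeneous function with $\|g\|_{C^{10}}\le\delta^4$. Put $\Gamma(\theta,w)=-\partial_sG(\theta,-w)$. By \eqref{normal}, on $M(\eps v)$ we have
$$Df_{G,\delta}(\nu)=-\delta\eps\,\Gamma(\theta,v+v_t)\,\theta+O(\delta\eps^2).$$
Recalling that $\eps=\delta^2$, we obtain
\begin{equation}\label{scaled}
\eps^{-1}\cH(F,\eps v)=P_1v+\delta\,\cN(v),
\end{equation}
where
$$\cN(v)=\cN_0(v)+O(\delta),\qquad\cN_0(v)=P_hv+(\partial_t+n-1)\Gamma(\theta,v+v_t).$$
Here $\cN$ is a function of $\theta$ and of the $2$-jet of $v$, affine in the second derivatives. The error is $O(\delta)$ in $C^6$ on bounded sets of jets. Let $\Pi f=(\int_\Sigma\varphi_if)_{i\le N}$, and define a vector field on $\bR^N$ by
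$$Y(\xi)=-\frac1n\,\Pi\big(P_h(\xi\cdot\varphi)+(n-1)\Gamma(\theta,\xi\cdot\varphi)\big).$$

\begin{lemm}\label{realize}
Let $\bB\subset\bR^N$ be a closed ball, $L$ a matrix, and $U$ a polynomial of degree at most $D$. There are $h$ and $G$, even in $\theta$, such that $Y(\xi)=L\xi+\nabla U(\xi)$ on $\bB$.
\end{lemm}

\begin{proof}
By Lemma \ref{skew} and Proposition \ref{kernel}(b), some $h\in\mathrm{span}\{\Theta_{ij}\}$ gives the linear map $\xi\mapsto-\frac1n\Pi P_h(\xi\cdot\varphi)$ the same skew-symmetric part as $L$. What remains to be realized is the gradient of a polynomial of degree at most $D$.

If $\Gamma=\sum_{j=1}^Dc_j(\theta)w^{j-1}$, then $\Pi\,\Gamma(\theta,\xi\cdot\varphi)$ is the gradient of
$$\sum_{j=1}^D\frac1j\int_\Sigma c_j\,(\xi\cdot\varphi)^j.$$
By Proposition \ref{kernel}(a), suitable even $c_j$ make this any polynomial of degree at most $D$ without constant term. Finally, we modify $\Gamma$ for large $|w|$ so that it has compact support and zero integral in $w$. It then comes from some $G\in C_c^\infty$.
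\end{proof}

\begin{prop}\label{center}
For small $\delta$ there is a vector field $Y_\delta$ with $\|Y_\delta-Y\|_{C^1(\bB)}=O(\delta)$ and the following property. Every solution $\xi:\bR\to\bB$ of $\xi'=\delta Y_\delta(\xi)$ determines a solution $v$ of $\cH(F,\eps v)=0$ with $\Pi(av(t,\cdot))=\xi(t)$. This $v$ is bounded in $C^4$ independently of $\delta$, depends continuously on $\xi(0)$, and is shifted in $t$ when $\xi$ is.
\end{prop}

\begin{proof}
Write $v=\xi\cdot\varphi+w$ with $\Pi(aw)=0$, and put $f^\perp=f-a\,(\Pi f)\cdot\varphi$. By \eqref{P1} and \eqref{scaled}, the equation is
$$(\partial_t+n)\xi'=-\delta\,\Pi\cN(v),\qquad P_1w=-\delta\,\cN(v)^\perp.$$
For $\lambda\ge0$ let $\cX_\lambda$ be the space of pairs $(\pi,w)$, with $\pi:\bR\to\bR^N$ and $\Pi(aw)=0$, normed by
$$\sup_te^{-\lambda|t|}\big(\|\pi\|_{C^{1,1/2}([t,t+1])}+\|w\|_{C^{2,1/2}([t,t+1]\times\Sigma)}\big).$$

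The operator $a^{-1}(S_0+b)$ is self-adjoint in $L^2(a)$. For its nonzero eigenvalues $\mu$, the roots of $z^2+nz+\mu$ stay away from the imaginary axis. By the standard theory on cylinders \cite{MP}, there is $\lambda>0$ such that $\partial_t+n$, and $P_1$ on $\{\Pi(aw)=0\}$, have bounded inverses on the corresponding weighted H\"older spaces for all weights in $[0,2\lambda]$.

Let $\psi:\bR^N\to\bR^N$ be smooth, compactly supported, and equal to the identity near $\bB$. Given $\xi_0\in\bR^N$ and $(\pi,w)$, put
$$\xi(t)=\xi_0+\int_0^t\pi,\qquad\tilde v=\psi(\xi)\cdot\varphi+w,$$
and define
$$\mathcal T(\pi,w)=-\delta\big((\partial_t+n)^{-1}\Pi\cN(\tilde v),\ P_1^{-1}\cN(\tilde v)^\perp\big).$$
This map sends the unit ball of $\cX_0$ into the ball of radius $C\delta$. On that unit ball it is $C\delta$-Lipschitz in $(\xi_0,\pi,w)$ for the $\cX_\lambda$ norm, in which the ball is complete. So it has a unique fixed point, which is $C\delta$-Lipschitz in $\xi_0$.

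The linearized fixed point equation is a contraction in both $\cX_\lambda$ and $\cX_{2\lambda}$. For two initial values $\xi_0,\xi_1$, the Taylor remainder is $O(\delta|\xi_0-\xi_1|^2)$ in $\cX_{2\lambda}$. Hence the fixed point is a $C^1$ function of $\xi_0$ with values in $\cX_{2\lambda}$.

Define $\delta Y_\delta(\xi_0)=\pi(0)$. By uniqueness, shifting the fixed point by $t$ gives the fixed point with initial value $\xi(t)$. Thus $\xi'=\delta Y_\delta(\xi)$. Moreover $\tilde v=\psi(\xi_0)\cdot\varphi+O(\delta)$ in the weighted norms, together with its $\xi_0$-derivative. On functions independent of $t$, the operator $(\partial_t+n)^{-1}$ is division by $n$. Therefore $Y_\delta=Y+O(\delta)$ in $C^1(\bB)$.

If $\xi$ stays in $\bB$, then $v=\tilde v$ solves the original equation. The $C^4$ bound follows from Schauder estimates applied to \eqref{scaled}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
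We may assume that $\cV$ has compact support. For small $\kappa>0$ consider the system on $\bR^d\times\bR^d$ given by
\begin{equation}\label{fast}
\omega_0'=\kappa^{-1}\zeta+D\cV(\omega_0)^T\zeta,\qquad\zeta'=-\kappa^{-1}\zeta+\cV(\omega_0).
\end{equation}
Its right-hand side is a linear map plus the gradient of $\zeta\cdot\cV(\omega_0)$. In the variables $\omega=\omega_0+\zeta$ and $\zeta$, it reads
$$\omega'=\cV(\omega-\zeta)+D\cV(\omega-\zeta)^T\zeta,\qquad\zeta'=-\kappa^{-1}\zeta+\cV(\omega-\zeta).$$
Let $\bB\subset\bR^{2d}$ be a ball whose interior contains $\{\omega\in B,\ |\zeta|\le1\}$. On $\bB$, all terms except $-\kappa^{-1}\zeta$ are bounded in $C^1$ independently of $\kappa$.

Consider any vector field within $\kappa$ of \eqref{fast} in $C^1(\bB)$. After a cutoff near $\partial\bB$, the invariant manifold theorem \cite{Fen} gives it an invariant graph $\zeta=\zeta(\omega)$ of $C^1$ norm $O(\kappa)$. The induced equation $\omega'=\cV'(\omega)$ satisfies $\|\cV'-\cV\|_{C^1(B)}=O(\kappa)$. We fix $\kappa$ so that this is less than $\eta$.

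Next we approximate $\zeta\cdot\cV(\omega_0)$ within $\kappa/2$ in $C^2(\bB)$ by a polynomial $U$, of degree at most $D$. We apply Proposition \ref{kernel} with $N=2d$, using Case 1 for (i) and Case 2 with $m=d+1$ for (ii). We take $b$ so small that $F_1$ is an integrand with $\|F_1-F_0\|_{C^3}<\eta_0$. We then choose $h$ and $G$ by Lemma \ref{realize}, with $L$ the linear part of \eqref{fast}.

For small $\delta$, the function $F$ in \eqref{F} is an integrand, and $Y_\delta$ is within $\kappa$ of \eqref{fast}. This defines $\cV'$. For $\omega\in\Lambda$, the curve $t\mapsto\Phi_{\delta t}(\omega)$ lifts to the invariant graph and gives a solution of $\xi'=\delta Y_\delta(\xi)$ in $\bB$. Let $v$ be the function given by Proposition \ref{center}, and set $E_\omega=E(\eps v)$.

By Proposition \ref{minimal}, $E_\omega$ is an $F$-minimizer. It is close to $E(0)$ at all scales, so the origin is its only singular point. The map $\omega\mapsto E_\omega$ is continuous, and it is injective because $\Pi(av(0,\cdot))=\xi(0)$. Shifting in $t$ gives $e^{-t}E_\omega=E_{\Phi_{\delta t}(\omega)}$.

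All of this holds for every admissible $g$, which proves the persistence statement. The other terms in \eqref{F} are even, so we can choose $g$ to make $F|_{\bS^n}$ an even polynomial. Finally, $F\to F_*$ in $C^2$ as first $b$ and then $\delta$ are taken small, and in case (ii) $F_*$ is the area integrand. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $\cV$ have a compact hyperbolic set in the interior of $B$. For small $\eta$, the field $\cV'$ has an orbit equivalent hyperbolic set in $\Lambda$; see \cite[Chapter 18]{KH}.

For (a), take the suspension of a hyperbolic automorphism of the $(k-1)$-torus. Embed it in some $\bR^d$ as a normally attracting submanifold, and choose $\omega$ with dense backward orbit.

For (b), take $d=3$ and a suspended horseshoe. It contains a minimal set $\Lambda_0$ which is not a closed orbit. For $\omega\in\Lambda_0$, the blow-ups of $E_\omega$ are all the $E_{\omega'}$ with $\omega'\in\Lambda_0$. If one of them is invariant under $\lambda Q$, then by minimality all of them are. Dilation by $\lambda$ then acts on this family as $Q^{-1}$, which is an isometry for the distance $\int_{E\triangle E'}e^{-|X|}$. So the flow on $\Lambda_0$ is equicontinuous. This is impossible, because the flow on a hyperbolic set is expansive and $\Lambda_0$ is not a closed orbit. \qed

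\section{Smooth minimizers and isolated singularities}

\subsection{Proof of Theorem \ref{smooth}}
Let $P_*$ be the operator \eqref{P1} with $b=0$. The exponents of its $\theta$-independent solutions solve
$$(p-1)(\lambda+1)(\lambda+n-1)+n-1=0.$$
In both cases they are real and satisfy $\lambda_-<\lambda_+<-1$. Every other mode has exponents outside $[\lambda_-,\lambda_+]$. The Fourier coefficients of a positive function are bounded by a multiple of its mean. Hence the positive solutions of $P_*w=0$ on $\bR\times\Sigma$ are exactly
\begin{equation}\label{positive}
c_+e^{\lambda_+t}+c_-e^{\lambda_-t},\qquad c_\pm\ge0,\quad c_++c_->0.
\end{equation}

Call a set $G$ \emph{$\beta$-trapped} on an interval $I$ if $G\triangle E(0)\subset\{|\phi|\le\beta\}$ for $t\in I$.

\begin{lemm}\label{decay}
There are $\beta,\ell>0$ such that the following holds for $F$ sufficiently $C^2$-close to $F_*$. Suppose that $G_1\subset G_2$ are $F$-minimizing and $\beta$-trapped on $(t-\ell,t+\ell)$. Then they have the form $E(u_1)$ and $E(u_2)$ on $[t-1,t+2]$, and $w=u_2-u_1$ satisfies
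$$\max_\Sigma w(t+1,\cdot)\le e^{-1}\min_\Sigma w(t,\cdot).$$
\end{lemm}

\begin{proof}
Otherwise, take counterexamples with $\beta\to0$, $\ell\to\infty$ and $F\to F_*$. By Proposition \ref{compact}, both boundaries are graphs tending to $C$ in $C^1_{loc}$. So $w$ solves a linear equation in divergence form whose coefficients converge locally uniformly to those of $P_*$. By the Harnack inequality, the normalized $w$ converge locally uniformly to a function \eqref{positive}. This contradicts $\lambda_+<-1$.
\end{proof}

We may assume that every $E_\omega=E(u_\omega)$ has $|u_\omega|<\beta/2$.

\emph{Step 1: a minimizer on one side.} Fix $\omega\in\Lambda_0$ and a nonzero smooth function $\chi\ge0$ supported in $B_3\setminus B_2$. For $\mu>0$, let $G_\mu$ minimize $P_F(G)+\mu\int_G\chi$ among sets equal to $E_\omega$ outside $B_4$. We use
$$P_F(G\cap E_\omega)+P_F(G\cup E_\omega)\le P_F(G)+P_F(E_\omega).$$
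Together with the strict minimality in Proposition \ref{minimal}, this gives $G_\mu\subset E_\omega$. Also $G_\mu\to E_\omega$ as $\mu\to0$.

By the regularity theory for almost minimizers \cite{DPM}, $\partial G_\mu$ is a smooth graph $u_\omega-w$ on any fixed compact annulus in $B_4$, once $\mu$ is small. Here $w\ge0$ is a supersolution of a linear equation. It is not identically zero because of the forcing term, so $w>0$.

Let $t_\mu$ be the infimum of those $t$ for which $G_\mu$ is $\beta$-trapped on $[t,0]$. Then $t_\mu\to-\infty$ as $\mu\to0$. Each $t_\mu$ is finite, since otherwise Lemma \ref{decay} would make $w$ unbounded as $t\to-\infty$.

A subsequence of $e^{-t_\mu}G_\mu$ converges to an $F$-minimizer $G\subset E_{\omega'}$ in $\bR^{n+1}$, with $\omega'\in\Lambda_0$. By the density estimates, $G$ has two properties.
\begin{itemize}
\item[($*$)] It is $\beta$-trapped on $(0,\infty)$, and the closure of $E(0)\setminus G$ meets $\bS^n\setminus\{|\phi|<\beta\}$.
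\end{itemize}
By Lemma \ref{decay}, near infinity $\partial G$ is a graph whose difference from $u_{\omega'}$ tends to zero. So $G$ has the same blow-downs as $E_{\omega'}$, as required.

\emph{Step 2: smoothness.} We claim that $\partial G$ is smooth if $F$ is close enough to $F_*$ and the $u_\omega$ are small enough. Otherwise, a sequence of such sets converges to an $F_*$-minimizer $G_*\subset E(0)$ satisfying ($*$). In particular $G_*\ne E(0)$. By Proposition \ref{compact}, it suffices to show that $\partial G_*$ is smooth. In Case 2 this is the uniqueness theorem of Hardt-Simon \cite[Theorem 2.1]{HS}: a minimizing boundary on one side of $C$, other than $C$, is smooth.

In Case 1, near infinity $G_*=E(-w)$ with $w\to0$. Moreover $w>0$ there, since otherwise strict minimality would give $G_*=E(0)$. By Schauder estimates and \eqref{positive}, we have $w_t\le-w$ and $|\nabla w|=o(w)$ for large $t$. Consider the Jacobi fields $j_0=-X\cdot\nu$ and $j=Z\cdot\nu$, where $Z$ generates a rotation in $SO(2)\times SO(2)$. Near infinity, $j_0>0$ and $j=o(j_0)$. So for each $\kappa>0$, the function
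$$\psi=\min(\kappa j_0\pm j,0)$$
is bounded and has bounded support.

By Theorem \ref{ASS} there are cutoffs $\zeta_k\to1$, vanishing near the singular set, with $\int|\nabla\zeta_k|^2\to0$. Let $R$ be a component of the regular set. Testing the first variation with $\zeta_kX$ shows that $R$ is unbounded. By stability, $R$ carries a positive Jacobi field $j_1$, as in \cite{FCS}. Computing the second variation of $\zeta_k\psi$ in two ways gives
$$\int_Rj_1^2\,\Psi\Big(\nabla\frac{\zeta_k\psi}{j_1},\nabla\frac{\zeta_k\psi}{j_1}\Big)=\int_R\psi^2\,\Psi(\nabla\zeta_k,\nabla\zeta_k)\longrightarrow0.$$
Thus $\psi/j_1$ is constant on $R$, and so $\psi=0$. Since $\kappa$ is arbitrary, $j=0$ and $j_0\ge0$.

Hence $G_*$ is $SO(2)\times SO(2)$-invariant, and $\lambda G_*\subset G_*$ for $\lambda\ge1$. Its singular set is invariant and has zero length, so it is contained in $\{0\}$.

Suppose that $0\in\partial G_*$. As $\lambda\to\infty$, the sets $\lambda G_*$ decrease to a nontrivial invariant minimizing cone contained in $G_*$. Write $F_*=\mathcal F(|z'|,|z''|)$. The $F_*$-mean curvature of $\{|x|=c|y|\}$ is a nonzero multiple of $\partial_1\mathcal F(1,c)/c-\partial_2\mathcal F(1,c)$. By convexity this is strictly decreasing in $c$, so it vanishes only at $c=1$. The limit cone is therefore $E(0)$, contradicting $G_*\ne E(0)$. So $\partial G_*$ is smooth.

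Finally, $\partial G$ has one end and no compact component, so it is connected. \qed

\subsection{Proof of Theorem \ref{finite}}
Area-minimizing cones in $\bR^8$ are smooth off the vertex and form a compact family. By the \L ojasiewicz inequality of Simon \cite{Simon}, the set $\mathcal D$ of their areas in $B_1$ is finite. This fact is used in a similar way by Edelen \cite{Ed} for the area functional.

Let $E$ be an $F$-minimizer in $B_1$, let $x\in\partial E\cap B_{1/2}$, and put $\Theta(r)=r^{-7}|\partial E\cap B_r(x)|$ for $r\le1/4$. By Proposition \ref{compact}, $\Theta$ is uniformly bounded.

For every $\gamma>0$ there is $\beta(\gamma)>0$ such that, if $\|F-1\|_{C^2}\le\beta(\gamma)$ and $\Theta(r)-\Theta(r/8)\le\beta(\gamma)$, then
\begin{itemize}
\item[(1)] $B_{r/2}(x)\setminus B_{r/4}(x)$ contains no singular point;
\item[(2)] $\Theta(r)$ and $\Theta(r/8)$ are within $\gamma$ of the same element of $\mathcal D$.
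\end{itemize}
Indeed, a rescaled sequence of counterexamples converges to an area minimizer which is conical on $B_1\setminus B_{1/8}$, by the monotonicity formula. By analyticity it is a cone in $B_1$, and this contradicts Proposition \ref{compact}.

Put $\beta_0=\beta(1)$. Choose $\gamma$ so that $4\gamma$ is smaller than $\beta_0$ and than all the gaps of $\mathcal D$, and let $\eta=\min(\beta_0,\beta(\gamma))$. Let $\mathfrak m(\Theta)$ be the measure of the set of points of $[0,\Theta]$ at distance more than $\gamma$ from $\mathcal D$. Then always
$$\mathfrak m(\Theta(r/8))\le\mathfrak m(\Theta(r)),$$
because either $\Theta$ drops or (2) holds. If (1) fails, then $\Theta$ drops by more than $\beta_0$, and so $\mathfrak m$ drops by at least $\beta_0/4$. Consequently, for a universal $K$, at most $K$ dyadic annuli about $x$ contain singular points of $B_{1/2}$.

A bounded set with this property at each of its points has at most $C^K$ elements. To see this, cover a set of positive diameter $\rho$ by $C$ pieces of diameter less than $\rho/100$. Each point sees another point at distance at least $\rho/3$, in an annulus which misses its own piece. So each piece has the same property with $K-1$, and we conclude by induction. \qed

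\end{document}
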